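\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand\R{\mathbb{R}}
\newcommand\Awr{{\boldsymbol{a}}}
\newcommand\Qwr{{\boldsymbol{q}}}
\newcommand\Rwr{{\boldsymbol{r}}}
\newcommand\eps{\varepsilon}
\newcommand\He{{\mathcal H}_\varepsilon}
\newcommand\Lin{{\mathcal A}}
\newcommand\Err{{\mathcal R}_{\kappa,J}}
\newcommand\HL{{\mathcal M}}
\newcommand\Tma{T_{\mathrm{max}}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\Step[1]{\medskip\noindent{\it Step~#1.}\quad}

\begin{document}

\title[Scattering above the ground state]{Scattering above the ground state for the focusing energy-subcritical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

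\begin{abstract}
For the focusing, mass-supercritical and energy-subcritical NLS, Fang, Xie and Cazenave~\cite{FXC} proved scattering in the potential well below the ground state. Slightly above the ground state, Nakanishi and Schlag~\cite{NS} classified the radial solutions of the 3D cubic equation. We study this region for arbitrary $H^1$ data, in all dimensions and for all such powers. We prove scattering in at least one time direction on a strictly larger well, and we show that near the ground state the scattering region extends up to a Lipschitz hypersurface of trapped data. If the critical Sobolev index is at most $1/2$, which includes the 3D cubic case, every solution in the region scatters, is trapped by the ground states, or blows up in finite time. For larger indices, the only other possibility is a global solution whose gradient is repeatedly very large.
\end{abstract}

\maketitle

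\section{Introduction}

We are interested in the large time behavior of the solutions of
\begin{equation} \label{NLS} \tag{NLS}
\begin{cases}
iu_t+\Delta u+|u|^\alpha u=0,\\
u(0)=\varphi\in H^1(\R^N),
\end{cases}
\end{equation}
where $N\ge1$ and the critical Sobolev index satisfies
\begin{equation} \label{fPwr}
s:=\frac N2-\frac2\alpha\in(0,1).
\end{equation}
Each $\varphi$ gives rise to a unique maximal solution $u\in C([0,\Tma),H^1(\R^N))$, and $\Tma<\infty$ forces $\|\nabla u(t)\|_{L^2}\to\infty$. (See~\cite{Caz}.) The flow preserves
\[
M(w)=\int|w|^2,\quad E(w)=\frac12\int|\nabla w|^2-\frac1{\alpha+2}\int|w|^{\alpha+2},\quad P(w)=\im\int\overline w\nabla w .
\]
We say that $u$ scatters if $\Tma=\infty$ and $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\infty$. Statements about negative times are obtained by considering $\overline u(-t)$.

Let $Q$ be the positive, radial $H^1$ solution of $-\Delta Q+Q=Q^{\alpha+1}$. With $\sigma=(1-s)/s$, we introduce the scale invariant ratios
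\[
\mathcal E(w)=\frac{E(w)M(w)^\sigma}{E(Q)M(Q)^\sigma},\qquad
\mathcal G(w)=\frac{\|\nabla w\|_{L^2}^2M(w)^\sigma}{\|\nabla Q\|_{L^2}^2M(Q)^\sigma}.
\]
Fang, Xie and Cazenave~\cite{FXC} proved scattering for all data in the potential well $\mathcal K=\{\mathcal E<1,\ \mathcal G<1\}$. The 3D cubic case had been settled in~\cite{HR,DHR}; see also~\cite{AN,Gue}. In the complementary region $\{\mathcal E<1,\ \mathcal G>1\}$, finite time blowup without symmetry or finite variance was obtained very recently, by Yang~\cite{Y} for the 3D cubic equation and by Liu and Yang~\cite{LY} for $N\ge2$ and $s\le1/2$. The level $\mathcal E=1$ was analyzed by Duyckaerts and Roudenko~\cite{DR1} (3D cubic case) and by Campos, Farah and Roudenko~\cite{CFR} (general case).

Less is known when $\mathcal E>1$. There are sufficient conditions for scattering or blowup for particular classes of data, notably of finite variance~\cite{DR2,Mi}. For the 3D cubic equation, Nakanishi and Schlag~\cite{NS} showed that every \emph{radial} solution with $\mathcal E$ slightly larger than $1$ scatters, blows up in finite time, or is trapped by the ground states. (See~\cite{AIKN} for radial solutions with combined powers.) They removed the symmetry assumption for the Klein-Gordon equation~\cite{NS2}. To our knowledge, this has not been done for~\eqref{NLS} for any $N$ and $\alpha$, and it is the purpose of this paper.

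We first factor out scaling and Galilean invariance. For $w\ne0$, set
\begin{equation} \label{fNorm}
w^\sharp(x)=\mu^{\frac2\alpha}e^{-i\mu\xi\cdot x}w(\mu x),\qquad \mu=\Bigl(\frac{M(w)}{M(Q)}\Bigr)^{\frac1{2s}},\quad \xi=\frac{P(w)}{M(w)} .
\end{equation}
Then $M(w^\sharp)=M(Q)$, $P(w^\sharp)=0$, $\mathcal E(w^\sharp)\le\mathcal E(w)$ and $\mathcal G(w^\sharp)\le\mathcal G(w)$. The solution with initial value $\varphi^\sharp$ is $u(\mu^2t)^\sharp$, up to a time dependent phase and translation. It scatters or blows up exactly when $u$ does. Thus all nonzero data with $\mathcal E\le1+\eps^2/E(Q)$ are accounted for by the invariant set
\[
\He=\{w\in H^1(\R^N);\ M(w)=M(Q),\ P(w)=0,\ E(w)\le E(Q)+\eps^2\}.
\]
The distance to the ground states is $d(w)=\inf_{\theta,x_0}\|w-e^{i\theta}Q(\cdot-x_0)\|_{H^1}$. We prove the following classification.

\begin{thm} \label{main}
Assume~\eqref{fPwr}. There exist $\eps_0,c_0,C_0>0$ such that, if $0<\eps\le\eps_0$ and $\varphi\in\He$, then the solution $u$ of~\eqref{NLS} has exactly one of the following properties.
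\begin{enumerate}[{\rm (i)}]
\item $u$ scatters.
\item $u$ is trapped: $\Tma=\infty$ and $d(u(t))\le C_0\eps$ for all large $t$.
\item $\Tma<\infty$.
\item $s>1/2$, $\Tma=\infty$ and $\displaystyle\limsup_{t\to\infty}\|\nabla u(t)\|_{L^2}\ge c_0\,\eps^{-\frac{2-2s}{2s-1}}$.
\end{enumerate}
Moreover, {\rm (iv)} does not occur if $\varphi$ is radial and $\alpha\le4$.
\end{thm}

In particular, the trichotomy (i)--(iii) holds for all data if $s\le1/2$. This covers every power in dimension one, the 2D quintic equation and the 3D cubic equation. For radial data it holds for every power if $N\ge3$.

The next two results give conditions for scattering in terms of the initial value alone, in the whole range~\eqref{fPwr}. The first one enlarges $\mathcal K$.

\begin{thm} \label{well}
Assume~\eqref{fPwr}. There exists $c_1>0$ such that if $\varphi\in H^1(\R^N)$ and
\begin{equation} \label{fWell}
\mathcal G(\varphi)<1,\qquad \mathcal E(\varphi)\le1+c_1(1-\mathcal G(\varphi))^2,
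\end{equation}
then $u$ scatters in at least one time direction. If $\varphi$ is real valued, then $u$ is defined on $\R$ and scatters in both directions.
\end{thm}

The second one is a sharp condition near $Q$. The function $\Psi$ below is the unstable mode of the linearized equation, and $X$ is its center-stable subspace.

\begin{thm} \label{graph}
Assume~\eqref{fPwr}. There exist a splitting $H^1(\R^N)=X\oplus\R\Psi$ into closed real subspaces, constants $r_0,c,C>0$ and a function $\Gamma$ from $B=\{z\in X;\ \|z\|_{H^1}<r_0\}$ to $(-r_0,r_0)$, with
\[
\Gamma(0)=0,\qquad|\Gamma(z)-\Gamma(z')|\le\|z-z'\|_{L^2},
\]
such that the following holds for $\varphi=Q+z+\ell\Psi$, where $z\in B$ and $|\ell|\le r_0$.
\begin{enumerate}[{\rm (i)}]
\item If $\ell<\Gamma(z)$, then $u$ scatters.
\item If $\ell=\Gamma(z)$, then $\Tma=\infty$ and $d(u(t))\le C\|z\|_{H^1}$ for all $t\ge0$.
\item If $\ell>\Gamma(z)$, then $d(u(t))\ge c$ for some $t>0$. If in addition $s\le1/2$, or $\varphi$ is radial and $\alpha\le4$, then $\Tma<\infty$.
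\end{enumerate}
\end{thm}

For $\varphi\in\mathcal K$ one has $\mathcal G(u(t))\le\mathcal E(\varphi)<1$ by~\cite[Lemma~3.1]{FXC}, so for small $\eps$ only case (i) of Theorem~\ref{main} is possible. Thus Theorem~\ref{main} contains the theorem of~\cite{FXC}. It is not an independent proof of it, since we use results built on that theory.

All nine combinations of (i)--(iii) for positive and negative times occur in every $\He$. Examples are given by data in $\mathcal K$, data with negative energy and finite variance, $e^{it}Q$, the solutions $Q^\pm$ of~\cite{CFR}, the data $e^{i\gamma|x|^2}Q$ with small $\gamma>0$, and their time reversals. By~\cite{DR2}, the solution issued from $e^{i\gamma|x|^2}Q$ scatters forward and blows up backward. It satisfies~\eqref{fWell} for large $t$, so the first conclusion of Theorem~\ref{well} cannot be strengthened to both directions.

Two questions are left open. We do not know whether case (iv) can occur. Also, we do not prove that trapped solutions split into a ground state and a free wave, as they do in the radial 3D cubic case~\cite{NS}. Invariant manifolds on which this happens were constructed by dispersive methods for particular equations~\cite{Sch,KS,Bec}. Theorem~\ref{graph} gives only orbital stability on the hypersurface, but it requires no spectral hypothesis and allows $\alpha<1$.

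As in~\cite{NS}, the heart of the matter is a one-pass property: a solution which leaves a neighborhood of the ground states does not come back. The proof in~\cite{NS} depends on the radial Sobolev inequality, and we replace it by two different arguments. If the solution leaves with a small gradient, we use compactness and the threshold classification of~\cite{CFR}. Such limits were used below the threshold by Duyckaerts and Merle~\cite{DM}; see also~\cite{Ma}. If it leaves with a large gradient, we use the mass-adapted virial weight invented by Yang~\cite{Y} and extended in~\cite{LY}. In these works the virial functional stays away from $0$, and the errors are bounded by a fraction of the total kinetic energy. Here it is only of size $\eps$ near the ground states. We therefore confine the errors to the region of low density, and we tune the density level to $\eps^2$, which makes both the errors and the boundary terms small.

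Section~\ref{sProof} derives Theorems~\ref{main} and~\ref{well} from the propositions established afterwards. Sections~\ref{sEnergy} and~\ref{sCauchy} contain the static estimates and the facts on~\eqref{NLS} that we need. Section~\ref{sNear} deals with solutions close to the ground states, and Sections~\ref{sLow} and~\ref{sHigh} with the two ways of leaving them. Theorem~\ref{graph} is proved in Section~\ref{sGraph}, and the virial inequality in the appendix.

\medskip

{\bf Notation:}\quad Function spaces are regarded as real spaces, with $\langle v,w\rangle=\re\int v\overline w$ and $\|w\|_{H^1}^2=\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2$. Unless otherwise indicated, constants depend only on $N$ and $\alpha$. We set
\[
\Rwr=\alpha+2,\qquad\Qwr=\frac{4(\alpha+2)}{N\alpha},\qquad\Awr=\frac{2\alpha(\alpha+2)}{4-(N-2)\alpha},
\]
and
\[
Y(w)=\|\nabla w\|_{L^2}^2-\|\nabla Q\|_{L^2}^2 .
\]
When $u$ is a solution with values in $\He$, we write $y(t)=Y(u(t))$.

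\section{Scheme of the proof of Theorems~\ref{main} and~\ref{well}} \label{sProof}

Here we deduce both theorems from the results of Sections~\ref{sEnergy}--\ref{sHigh}. Let $u$ be a solution in $\He$, with $\eps$ small. We say that $u$ is \emph{tame} on an interval $I$ if one of the following holds:
\begin{enumerate}[{\rm (a)}]
\item $s\le1/2$;
\item $s>1/2$ and $\|\nabla u(t)\|_{L^2}\le c_0\eps^{-\frac{2-2s}{2s-1}}$ for $t\in I$;
\item $s>1/2$, $\alpha\le4$ and $u$ is radial.
\end{enumerate}
The constant $c_0$ is fixed in Proposition~\ref{pHigh}. An \emph{excursion} is a compact interval on which $|y|\ge\eps$, with equality at both ends. It is positive or negative according to the sign of $y$.

Let $\delta$ be the constant of Proposition~\ref{pNear}. By Proposition~\ref{pLow}, $y$ cannot reach $-\delta$ during a negative excursion. By Proposition~\ref{pHigh}~(i), it cannot reach $\delta$ during a positive excursion on which $u$ is tame. Corollary~\ref{cNear} then gives the one-pass property:
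\begin{equation} \label{fOne}
|y|\le C_2\eps\quad\text{on every negative excursion and every tame positive one.}
\end{equation}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Suppose $\Tma=\infty$ and $u$ is tame on some interval $[t_0,\infty)$. If $|y(t)|>\eps$ for all large $t$, then $y(t)<-\eps$ for large $t$ by Proposition~\ref{pHigh}~(ii), and $u$ scatters by Proposition~\ref{pDR}. Otherwise, every large $t$ with $|y(t)|>\eps$ belongs to an excursion contained in $[t_0,\infty)$. Hence $|y(t)|\le C_2\eps$ for large $t$ by~\eqref{fOne}, and $u$ is trapped by Lemma~\ref{lDist}.

A global solution which is tame on no interval $[t_0,\infty)$ satisfies (iv). So one of (i)--(iv) holds, and one of (i)--(iii) holds if $\varphi$ is radial and $\alpha\le4$. In case (i), $\|u(t)\|_{L^\Rwr}\to0$ and $\|\nabla u(t)\|_{L^2}^2\to2E(\varphi)$. Therefore the four cases exclude each other if $\eps_0$ is small.
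\end{proof}

\begin{proof}[Proof of Theorem~$\ref{well}$]
We may assume $\varphi\ne0$ and replace $\varphi$ by $\varphi^\sharp$, which still satisfies~\eqref{fWell}. Then $\varphi\in\He$ with $\eps=(c_1E(Q))^{1/2}(1-\mathcal G(\varphi))$, while $y(0)=-\|\nabla Q\|_{L^2}^2(1-\mathcal G(\varphi))$. If $c_1$ is small, then $\eps\le\eps_0$ and $y(0)<-C_2\eps$. Let $I\ni0$ be the largest interval on which $u$ exists and $y<-\eps$. The solution is bounded in $H^1$ on $I$. If $I$ were bounded, its closure would thus be a negative excursion, contradicting~\eqref{fOne}. So $I$ contains a half-line, and Proposition~\ref{pDR} gives scattering in that direction. For real $\varphi$, we have in addition $u(-t)=\overline u(t)$.
\end{proof}

\section{Energy inequalities} \label{sEnergy}

The function $Q$ is smooth and decays exponentially. Since $Q>0$ and $|\Delta Q|\le CQ$, Harnack's inequality and interior estimates give $|\nabla Q|\le CQ$. The sharp Gagliardo-Nirenberg inequality~\cite{W1} states that
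\begin{equation} \label{fGN}
\frac{\|w\|_{L^\Rwr}^\Rwr}{\|Q\|_{L^\Rwr}^\Rwr}\le\Bigl(\frac{\|\nabla w\|_{L^2}}{\|\nabla Q\|_{L^2}}\Bigr)^{\frac{N\alpha}2}\quad\text{if }M(w)=M(Q).
\end{equation}
The virial functional $K$ vanishes at $Q$ by Pohozaev's identity, so that
\begin{equation} \label{fK}
K(w):=2\|\nabla w\|_{L^2}^2-\frac{N\alpha}{\alpha+2}\|w\|_{L^\Rwr}^\Rwr=N\alpha(E(w)-E(Q))-s\alpha Y(w).
\end{equation}
The equation for $Q$ gives
\begin{equation} \label{fY}
Y(Q+v)+M(Q+v)-M(Q)=2\langle v,Q^{\alpha+1}\rangle+\|v\|_{H^1}^2 .
\end{equation}
The action $S=E+M/2$ is of class $C^2$ on $H^1$, and
\begin{equation} \label{fS}
S(Q+v)=S(Q)+\tfrac12\langle Lv,v\rangle+o(\|v\|_{H^1}^2),
\end{equation}
where
\[
Lv=L_+\re v+iL_-\im v,\quad L_+=-\Delta+1-(\alpha+1)Q^\alpha,\quad L_-=-\Delta+1-Q^\alpha .
\]
It is known~\cite{W2,Kw} that $L_-\ge0$, that $L$ has exactly one negative eigenvalue (counting multiplicity), and that its kernel is $Z=\operatorname{span}\{iQ,\partial_1Q,\dots,\partial_NQ\}$. Note that $LQ=-\alpha Q^{\alpha+1}$. We denote by $v^\perp$ the $L^2$-orthogonal projection of $v$ onto $Z^\perp$.

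\begin{lem} \label{lCoer}
Let $\psi\in H^1$ satisfy $\langle L\psi,\psi\rangle<0$. There exists $c(\psi)>0$ such that $\langle Lv,v\rangle\ge c(\psi)\|v^\perp\|_{H^1}^2$ for all $v\in H^1$ with $\langle L\psi,v\rangle=0$.
\end{lem}

\begin{proof}
It suffices to consider $v\perp Z$. If the estimate fails, there are such functions $v_n$ with $\|v_n\|_{H^1}=1$ and $\limsup\langle Lv_n,v_n\rangle\le0$. The potential terms are weakly continuous, so a weak limit $v$ satisfies $v\ne0$, $v\perp Z$, $\langle L\psi,v\rangle=0$ and $\langle Lv,v\rangle\le0$. The quadratic form is then nonpositive on $\R\psi\oplus\R v\oplus Z$, which has dimension $\dim Z+2$. This contradicts the min-max principle.
\end{proof}

We use the usual modulation~\cite{W2,CFR}. By the implicit function theorem, if $d(w)$ is small, then
\begin{equation} \label{fMod}
w(\cdot+x_0)=e^{i\theta}(Q+v),\qquad v\perp Z,\qquad\|v\|_{H^1}\le Cd(w),
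\end{equation}
and the parameters $\theta,x_0$ are $C^1$ functions of $t$ when $w=u(t)$ solves~\eqref{NLS}.

\begin{lem} \label{lDist}
There exists $\delta_1>0$ such that if $0<\eps\le\delta_1$, $w\in\He$ and $|Y(w)|\le\delta_1$, then $d(w)\le C(|Y(w)|+\eps)$.
\end{lem}

\begin{proof}
A sequence with $M(w_n)=M(Q)$, $Y(w_n)\to0$ and $\limsup E(w_n)\le E(Q)$ is optimizing for~\eqref{fGN}. By concentration-compactness~\cite{Li} and the uniqueness of $Q$, it satisfies $d(w_n)\to0$. So $d(w)$ is as small as we wish if $\delta_1$ is small, and we may use~\eqref{fMod}. We split $v$ into a multiple of $Q$ and a function orthogonal to $Q^{\alpha+1}$. Lemma~\ref{lCoer} with $\psi=Q$ yields $\langle Lv,v\rangle\ge c\|v\|_{H^1}^2-C\langle v,Q^{\alpha+1}\rangle^2$. Together with~\eqref{fY} and~\eqref{fS}, this gives $\|v\|_{H^1}^2\le C(\eps^2+Y(w)^2+\|v\|_{H^1}^4)$, and the last term can be absorbed.
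\end{proof}

Given $w\in H^1$, $1\le j\le N$ and $z\in\R$, let $\rho_j(z)$ be the integral of $|w|^2$ over the hyperplane $\{x_j=z\}$. (If $N=1$, then $\rho_1=|w|^2$.) For $0<\kappa\le1$ and $J\ge1$, we set
\[
\Omega_j=\{x\in\R^N;\ \rho_j(x_j)<\kappa\},\qquad\Err(w)=\sum_{j=1}^N\int_{\Omega_j}\Bigl(|w|^{\alpha+2}+\frac1J|\nabla w|^2\Bigr).
\]
This will be the error term in the virial inequality. Estimate~\eqref{fRb} below is essentially Lemma~3.2 in~\cite{LY}.

\begin{lem} \label{lErr}
With constants independent of $\kappa$ and $J$,
\begin{align}
\Err(w)&\le C\bigl(\kappa^{\frac34}+d(w)^{\frac32}\bigr)&&\text{if }d(w)\le1,\label{fRa}\\
\Err(w)&\le C\bigl(\kappa^{\frac\alpha2}+J^{-1}\bigr)\|w\|_{H^1}^2&&\text{if }s\le1/2,\label{fRb}\\
\Err(w)&\le C\bigl((\kappa^{1-s}\|\nabla w\|_{L^2}^{2s-1})^\alpha+J^{-1}\bigr)\|w\|_{H^1}^2&&\text{if }s>1/2.\label{fRc}
\end{align}
\end{lem}

\begin{proof}
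For~\eqref{fRa}, we may assume $w=Q+v$ with $\|v\|_{H^1}\le2d(w)$. The integral of $|v|^2$ over a hyperplane is at most $\|v\|_{H^1}^2$. Hence the density $\rho_j^Q$ associated with $Q$ is at most $C(\kappa+d(w)^2)$ where $\rho_j<\kappa$, and
\[
\int_{\Omega_j}Q^2\le C(\kappa+d(w)^2)^{\frac34}\int_\R(\rho_j^Q)^{\frac14}.
\]
The last integral is finite, $Q^{\alpha+2}+|\nabla Q|^2\le CQ^2$, and $v$ contributes $O(d(w)^2)$ to $\Err(w)$. This proves~\eqref{fRa}.

Estimate~\eqref{fRb} is obvious if $N=1$. If $N\ge2$ and $s\le1/2$, then $\beta=(N-1)\alpha/4\le1$, and the Gagliardo-Nirenberg inequality in $\R^{N-1}$ gives
\begin{equation} \label{fSlice}
\int_{\{x_j=z\}}|w|^{\alpha+2}\le C\rho_j(z)^{\frac\alpha2}\rho_j(z)^{1-\beta}\Bigl(\int_{\{x_j=z\}}|\nabla w|^2\Bigr)^\beta .
\end{equation}
We obtain~\eqref{fRb} by integrating over $\{\rho_j<\kappa\}$.

Finally, let $s>1/2$, so that $N\ge2$ and $m:=2+\frac4{N-1}<\Rwr$. Set $\widetilde w=\chi(\rho_j(x_j)/\kappa)w$, where $\chi$ is a smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $|\rho_j'(z)|^2\le4\rho_j(z)\int_{\{x_j=z\}}|\nabla w|^2$, we have $\|\nabla\widetilde w\|_{L^2}\le C\|\nabla w\|_{L^2}$. Inequality~\eqref{fSlice} for $\widetilde w$, with $\alpha$ replaced by $m-2$, gives $\|\widetilde w\|_{L^m}^m\le C\kappa^{\frac2{N-1}}\|\nabla w\|_{L^2}^2$. We insert this in the Gagliardo-Nirenberg inequality
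\[
\|\widetilde w\|_{L^\Rwr}\le C\|\widetilde w\|_{L^m}^{1-\vartheta}\|\nabla\widetilde w\|_{L^2}^\vartheta,\qquad\Rwr(1-\vartheta)=(N+1)\alpha(1-s).
\]
The result is $\int_{\Omega_j}|w|^{\alpha+2}\le C\kappa^{\alpha(1-s)}\|\nabla w\|_{L^2}^{2+\alpha(2s-1)}$, which implies~\eqref{fRc}.
\end{proof}

\section{The Cauchy problem} \label{sCauchy}

We use Strichartz estimates and continuous dependence in $H^1$ without further comment. We also need the weak continuity of the flow. Suppose the solutions $u_n$ are bounded in $L^\infty(I,H^1)$, where $I\ni0$ is a compact interval, and $u_n(0)\rightharpoonup\psi$ in $H^1$. Then the solution $U$ with initial value $\psi$ exists on $I$, and $u_n(t)\rightharpoonup U(t)$ for all $t\in I$. This follows from the theorems of Ascoli and Rellich and from uniqueness in $L^\infty(I,H^1)$. (See Chapters~3 and~4 of~\cite{Caz}.)

We rely on two known scattering results. The first is contained in Theorems~1.2 and~1.3 of~\cite{CFR}.

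\begin{prop} \label{pCFR}
If $M(\varphi)=M(Q)$, $E(\varphi)=E(Q)$ and $Y(\varphi)<0$, then $u$ is defined on $\R$, $Y(u(t))<0$ for all $t$, and $u$ scatters in at least one time direction.
\end{prop}

The second is the criterion of Duyckaerts and Roudenko~\cite[Section~3.2]{DR2}; see also~\cite{Dinh}. Its last assertion is a consequence of~\eqref{fGN}.

\begin{prop} \label{pDR}
Let $M(\varphi)=M(Q)$ and $\Tma=\infty$. If $\limsup_{t\to\infty}\|u(t)\|_{L^\Rwr}<\|Q\|_{L^\Rwr}$, then $u$ scatters. This applies in particular if $\limsup_{t\to\infty}Y(u(t))<0$.
\end{prop}

The stability of scattering is standard, and we need it in the following form.

\begin{lem} \label{lStab}
Let $U$ be a solution which scatters, and let $u_n$ be solutions with $u_n(0)\to U(0)$ in $H^1$. Then $u_n$ scatters for large $n$, and $\sup_{t\ge0}\|u_n(t)-U(t)\|_{H^1}\to0$.
\end{lem}

\begin{proof}
Suppose $\|e^{i\cdot\Delta}\varphi\|_{L^\Awr((0,\infty),L^\Rwr)}<\eta$ with $\eta$ small. By~\cite[Section~2]{CW} (see also~\cite[Section~4]{FXC}), $u$ scatters and $\|u\|_{L^\Awr((0,\infty),L^\Rwr)}\le2\eta$. Since
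\[
\||u|^\alpha u\|_{L^{\Qwr'}W^{1,\Rwr'}}\le C\|u\|_{L^\Awr L^\Rwr}^\alpha\|u\|_{L^\Qwr W^{1,\Rwr}},
\]
Strichartz estimates give $\sup_{t\ge0}\|u(t)-e^{it\Delta}\varphi\|_{H^1}\le C\eta^\alpha\|\varphi\|_{H^1}$. Because $U$ scatters, the smallness condition holds for $\varphi=U(T)$ if $T$ is large, hence for $\varphi=u_n(T)$ if $n$ is large. Using continuous dependence on $[0,T]$, we find
\[
\limsup_{n\to\infty}\sup_{t\ge0}\|u_n(t)-U(t)\|_{H^1}\le C\eta^\alpha\sup_{t\ge0}\|U(t)\|_{H^1},
\]
and $\eta$ is arbitrary.
\end{proof}

The linearization of~\eqref{NLS} at $e^{it}Q$ is $v_t=\Lin v$, with $\Lin=-iL$. The operator $\Lin$ is a bounded perturbation of $i(\Delta-1)$ on $H^1$, $L^2$ and $H^{-1}$. It generates a group on these spaces, which satisfies the $L^2$ Strichartz estimates on bounded intervals. We compare solutions in $L^2$, because this requires no smoothness of the nonlinearity beyond $C^1$.

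\begin{lem} \label{lLin}
Given $T>0$, the following holds for all small $\beta>0$. If $\|\psi-Q\|_{H^1}\le\beta$ and $\|\widetilde\psi-Q\|_{H^1}\le\beta$, then the corresponding solutions $u,\widetilde u$ exist on $[0,T]$, and
\[
\|e^{-iT}(\widetilde u(T)-u(T))-e^{T\Lin}(\widetilde\psi-\psi)\|_{L^2}\le\|\widetilde\psi-\psi\|_{L^2}.
\]
\end{lem}

\begin{proof}
Let $F(\zeta)=|\zeta|^\alpha\zeta$. The function $W=e^{-it}(\widetilde u-u)$ solves $W_t=\Lin W+i\mathcal VW$, where
\[
\mathcal V=\int_0^1\bigl[F'(e^{-it}u+\tau W)-F'(Q)\bigr]d\tau .
\]
By continuous dependence, $\mathcal V\to0$ in $L^\infty((0,T),L^{\Rwr/\alpha})$ as $\beta\to0$. Thus $\|\mathcal VW\|_{L^{\Qwr'}L^{\Rwr'}}\le o(1)\|W\|_{L^\Qwr L^\Rwr}$ on $(0,T)$. Strichartz estimates give first $\|W\|_{L^\Qwr L^\Rwr}\le C(T)\|W(0)\|_{L^2}$, and then the result.
\end{proof}

\section{Solutions near the ground states} \label{sNear}

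The following estimate plays the role of the ejection lemma of~\cite{NS}. It is modeled on the virial estimates used at the threshold in~\cite{DR1}.

\begin{prop} \label{pNear}
There exist $0<\delta\le\min\{\delta_1,1\}$ and $C_1\ge1$ with the following property. Let $u$ be a solution in $\He$ such that $0<\eps\le|y|\le\delta$ on $[t_1,t_2]$. Then
\begin{gather}
\int_{t_1}^{t_2}|y|\le C_1(|y(t_1)|+|y(t_2)|),\label{fInt}\\
|y(t)|\le C_1\Bigl(|y(t_1)|+\int_{t_1}^t|y|\Bigr),\qquad t_1\le t\le t_2.\label{fSup}
\end{gather}
Moreover, $u(t,\cdot+x(t))=e^{i(t+\theta(t))}(Q+v(t))$ on $[t_1,t_2]$, with
\begin{equation} \label{fPar}
\|v\|_{H^1}+|x'|+|\theta'|\le C|y|.
\end{equation}
\end{prop}

\begin{proof}
Lemma~\ref{lDist} and~\eqref{fMod} provide the decomposition, with $v\perp Z$ and $\|v\|_{H^1}\le C|y|$. The equation becomes
\begin{equation} \label{fv}
v_t=-iLv-i\theta'(Q+v)+x'\cdot\nabla(Q+v)+R(v),\qquad\|R(v)\|_{H^{-1}}=o(\|v\|_{H^1}).
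\end{equation}
Pairing~\eqref{fv} with $iQ$ and $\partial_jQ$, we get $|x'|+|\theta'|\le C\|v\|_{H^1}$, hence~\eqref{fPar}.

Let $\Lambda Q=\frac N2Q+x\cdot\nabla Q$. We have $\langle Q,\Lambda Q\rangle=0$ and $\langle\partial_jQ,i\Lambda Q\rangle=0$. The scaling identity $L(\frac2\alpha Q+x\cdot\nabla Q)=-2Q$ shows that $L\Lambda Q=-2Q-s\alpha Q^{\alpha+1}$. Set
\[
a=\langle v,i\Lambda Q\rangle,\qquad b=2\langle v,Q^{\alpha+1}\rangle .
\]
Since $M(u)=M(Q)$, we have $2\langle v,Q\rangle=-\|v\|_{L^2}^2$, and $b=y+O(y^2)$ by~\eqref{fY}. Therefore~\eqref{fv} gives
\[
a'=2\langle v,Q\rangle+s\alpha\langle v,Q^{\alpha+1}\rangle+o(|y|)=\frac{s\alpha}2y+o(|y|),\qquad|b'|\le C|y|,
\]
where $o(|y|)/|y|\to0$ uniformly as $\delta\to0$. As $y$ has constant sign and $|a|\le C|y|$, the first relation yields~\eqref{fInt} for small $\delta$. The second yields~\eqref{fSup}, because $|y|/2\le|b|\le2|y|$.
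\end{proof}

We fix $\delta$ from now on and set $C_2=C_1(1+2C_1)$. The next statement is immediate from~\eqref{fInt} and~\eqref{fSup}.

\begin{cor} \label{cNear}
Let $u$ be a solution in $\He$. On an excursion where $|y|\le\delta$, one has $|y|\le C_2\eps$. Furthermore, the inequalities $\eps\le|y|\le\delta$ cannot hold on an unbounded interval.
\end{cor}

\section{Exit with a small gradient} \label{sLow}

\begin{prop} \label{pLow}
The following holds for all sufficiently small $\eps>0$. Let $u$ be a solution in $\He$ such that $y(t_1)=-\eps$, $y(t_2)=-\delta$ and $-\delta\le y\le-\eps$ on $[t_1,t_2]$. Then $u$ scatters, and $y(t)<-\eps$ for all $t\ge t_2$.
\end{prop}

\begin{proof}
Consider $\eps_n\to0$ and solutions $u_n$ in $\mathcal H_{\eps_n}$ which satisfy the hypotheses on $[-T_n,0]$. It is enough to prove the conclusion along a subsequence. By~\eqref{fSup} and Gronwall's lemma, $\delta\le C_1\eps_ne^{C_1T_n}$, so that $T_n\to\infty$. By~\eqref{fInt},
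\begin{equation} \label{fIntn}
\int_{-T_n}^0|y_n|\le2C_1\delta .
\end{equation}
After a space translation, $x_n(0)=0$. Then~\eqref{fPar} and~\eqref{fIntn} show that $|x_n|\le C$ on $[-T_n,0]$.

Passing to a subsequence, $u_n(0)\rightharpoonup\psi$ in $H^1$. By weak continuity, the solution $U$ with initial value $\psi$ exists on $(-\infty,0]$, and $u_n(t)\rightharpoonup U(t)$ for $t\le0$. Since $x_n(t)$ is bounded, \eqref{fPar} and weak lower semicontinuity give $d(U(t))\le C\liminf|y_n(t)|$. Fatou's lemma now shows that
\[
\int_{-\infty}^0d(U(t))\,dt<\infty .
\]
Hence $d(U(t))\to0$ along a sequence of times tending to $-\infty$. Consequently $M(\psi)=M(Q)$, $E(\psi)=E(Q)$, and $U$ does not scatter for negative times.

No mass is lost in the limit, so $u_n(0)\to\psi$ in $L^2$, and therefore in $L^\Rwr$. Since $\limsup E(u_n(0))\le E(\psi)$, the convergence is strong in $H^1$. In particular, $Y(\psi)=-\delta$. By Proposition~\ref{pCFR}, $U$ scatters for positive times and $Y(U(t))<0$ for all $t$. As $t\to\infty$, $Y(U(t))\to2E(Q)-\|\nabla Q\|_{L^2}^2<0$. Thus $\sup_{t\ge0}Y(U(t))<0$, and Lemma~\ref{lStab} gives the conclusion for large $n$.
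\end{proof}

\section{Exit with a large gradient} \label{sHigh}

The preceding argument is of no use when $y>0$, since the limit solution then blows up and says nothing about $u_n$ at later times. We prove instead the following result by a monotonicity formula.

\begin{prop} \label{pHigh}
There exists $c_0>0$ such that, for all sufficiently small $\eps>0$, every solution $u$ in $\He$ has the following properties.
\begin{enumerate}[{\rm (i)}]
\item If $u$ is tame on a positive excursion, then $y<\delta$ on this excursion.
\item There is no interval $[t_1,\infty)$ on which $u$ is defined, is tame, and satisfies $y\ge\eps$.
\end{enumerate}
\end{prop}

We use the following form of the virial inequality of~\cite{Y,LY}, which is proved in the appendix.

\begin{lem} \label{lVir}
Let $0<\kappa\le1$, $J\ge1$, and let $u\in C(I,H^1)$ solve~\eqref{NLS} with $M(u)=M(Q)$. There exist functions $g_j(t,z)$ on $I\times\R$, Lipschitz in $z$, with $0\le\partial_zg_j\le1$ and $0\le g_j\le e^JM(Q)/\kappa$, such that
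\[
V(t)=\sum_{j=1}^N\im\int g_j(t,x_j)\,\overline u\,\partial_ju\,dx
\]
is locally Lipschitz and satisfies $V'\le K(u)+C\Err(u)$ a.e. on $I$. The constant $C$ does not depend on $\kappa$ or $J$.
\end{lem}

\begin{proof}[Proof of Proposition~$\ref{pHigh}$]
Set $\eta=s\alpha\delta/(10C_1)$. Let $I$ be an interval on which $u$ is tame and $y\ge\eps$. We construct a locally Lipschitz function $V$ on $I$ such that
\begin{equation} \label{fV}
V'\le-\frac{s\alpha}2y,\qquad|V|\le C(\eps)\|\nabla u\|_{L^2},\qquad|V(t)|\le\eta\ \text{ whenever }y(t)=\eps .
\end{equation}
Note that by~\eqref{fK}, for small $\eps$,
\begin{equation} \label{fKy}
K(u)\le N\alpha\eps^2-s\alpha y\le-\tfrac34s\alpha y\quad\text{on }I.
\end{equation}

\Step1 Cases (a) and (b) of tameness. We take the function $V$ of Lemma~\ref{lVir} with $\kappa=D\eps^2$. The constants are chosen in the order $\delta_2$, $J$, $D$, $c_0$, and $\eps$ is then taken small.

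At times when $\eps\le y\le\delta_2$, Lemma~\ref{lDist} and~\eqref{fRa} give
\[
C\Err(u)\le C'\bigl(D^{\frac34}\eps^{\frac12}+\delta_2^{\frac12}\bigr)y .
\]
We fix a small $\delta_2$, depending only on $N$ and $\alpha$, with $C'\delta_2^{1/2}\le s\alpha/8$. At times when $y\ge\delta_2$, we have $\|u\|_{H^1}^2\le Cy$, so that~\eqref{fRb} and~\eqref{fRc} give
\[
C\Err(u)\le C''(J^{-1}+\zeta)y,\qquad\zeta=\begin{cases}(D\eps^2)^{\frac\alpha2}&\text{in case (a)},\\(D^{1-s}c_0^{2s-1})^\alpha&\text{in case (b)}.\end{cases}
\]
We fix $J$ with $C''/J\le s\alpha/8$.

Suppose now $y(t)=\eps$. Then $u(t,\cdot+x_0)=e^{i\theta}(Q+v)$ with $\|v\|_{H^1}\le C\eps$, and
\begin{equation} \label{fCur}
|\im(\overline u\nabla u)|(t,\cdot+x_0)\le Q|\nabla v|+|\nabla Q||v|+|v||\nabla v| .
\end{equation}
Since $P(u)=0$, we may replace $g_j(t,x_j)$ by $g_j(t,x_j)-g_j(t,x_{0,j})$ in the definition of $V(t)$. We bound this weight by $|x-x_0|$ for the first two terms of~\eqref{fCur}, and by $e^JM(Q)/\kappa$ for the third. This yields
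\[
|V(t)|\le C\eps+Ce^J/D .
\]
We fix $D$ so that the last term is at most $\eta/2$. If $s>1/2$, we then fix $c_0$ so that $C''\zeta\le s\alpha/8$ in case (b). For small $\eps$, we obtain $|V(t)|\le\eta$, and $C\Err(u)\le s\alpha y/4$ on all of $I$. In view of~\eqref{fKy}, this proves~\eqref{fV}.

\Step2 Case (c). Here the classical weight of~\cite{OT} suffices. Let $g$ be smooth, with $0\le g'\le1$, $g(r)=r$ for $r\le1$ and $g$ constant for $r\ge2$. Set $R=\eps^{-3/4}$ and $V=\im\int Rg(|x|/R)\,\overline u\,\partial_ru$. The localized virial identity and the radial Sobolev inequality give
\[
V'\le K(u)+CR^{-2}+C\int_{\{|x|>R\}}|u|^{\alpha+2}\le K(u)+CR^{-2}+CR^{-\frac{(N-1)\alpha}2}\|\nabla u\|_{L^2}^{\frac\alpha2}.
\]
Since $(N-1)\alpha>4$ and $\alpha\le4$, the error is at most $C\eps^{3/2}(1+y)\le C\eps^{1/2}y$. If $y(t)=\eps$, then $|V(t)|\le CR\eps=C\eps^{1/4}$ by~\eqref{fCur}. So~\eqref{fV} holds for small $\eps$.

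\Step3 Conclusion. If $I$ is an excursion, then~\eqref{fV} gives $\int_Iy\le4\eta/(s\alpha)=2\delta/(5C_1)$. If $y$ reached $\delta$ on $I$, then~\eqref{fSup}, applied up to the first such time, would give $\delta\le C_1\eps+2\delta/5$. This is false for small $\eps$, which proves (i).

If $I=[t_1,\infty)$, then $\Theta(t)=\int_{t_1}^ty$ tends to infinity. Since $\|\nabla u\|_{L^2}^2\le C(\eps)y$, we deduce from~\eqref{fV} that $\frac{s\alpha}2\Theta\le V(t_1)+C(\eps)\sqrt{\Theta'}$. Hence $\Theta'\ge c(\eps)\Theta^2$ for large $t$, which is impossible on a half-line. This proves (ii).
\end{proof}

\section{The center-stable manifold} \label{sGraph}

We prove Theorem~\ref{graph} by combining an invariant cone, in the manner of Bates and Jones~\cite{BJ}, with a connectedness argument. Locating the manifold as the threshold between the two kinds of exit is an idea used in~\cite{KNS} for the wave equation.

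There exist $e_0>0$ and a nonzero Schwartz function $\Psi=\Psi_1+i\Psi_2$ such that $\Lin\Psi=e_0\Psi$ and $\Lin\overline\Psi=-e_0\overline\Psi$. (See~\cite[Lemma~3.2]{CFR}.) This means $L_+\Psi_1=-e_0\Psi_2$ and $L_-\Psi_2=e_0\Psi_1$. In particular $L_-\Psi_2\ne0$, so that
\begin{equation} \label{fPsi}
\langle L\Psi_1,\Psi_1\rangle=-e_0\langle\Psi_1,\Psi_2\rangle=-\langle L_-\Psi_2,\Psi_2\rangle<0 .
\end{equation}
Lemma~\ref{lCoer} with $\psi=Q$ then shows that $\nu:=\langle\Psi,Q^{\alpha+1}\rangle\ne0$. We normalize $\Psi$ by $\|\Psi\|_{L^2}=1$ and $\nu>0$, and we define
\[
\lambda(w)=\frac{\langle w,i\overline\Psi\rangle}{2\langle\Psi_1,\Psi_2\rangle},\qquad X=\{w\in H^1;\ \lambda(w)=0\}.
\]
Thus $\lambda(\Psi)=1$ and $\lambda(\overline\Psi)=0$.

\begin{lem} \label{lGroup}
$\|e^{t\Lin}w-e^{e_0t}\lambda(w)\Psi\|_{L^2}\le C_3(1+t)\|w\|_{L^2}$ for all $t\ge0$ and $w\in L^2$.
\end{lem}

\begin{proof}
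The group preserves the forms $\langle Lv,v\rangle$ and $\langle v,iw\rangle$. Hence it commutes with the projection $\Pi w=w-\lambda(w)\Psi-\lambda(\overline w)\overline\Psi$, and
\begin{equation} \label{fDual}
\langle e^{t\Lin}\Pi v,iw\rangle=\langle v,ie^{-t\Lin}\Pi w\rangle .
\end{equation}
Let $w\in H^1$ and $v(t)=e^{t\Lin}\Pi w$. From $\lambda(v)=\lambda(\overline v)=0$ we get $\langle L\Psi_1,v\rangle=0$. By~\eqref{fPsi}, Lemma~\ref{lCoer} and the conservation of $\langle Lv,v\rangle$, it follows that $\|v(t)^\perp\|_{H^1}\le C\|w\|_{H^1}$ for $t\in\R$. Since $v_t=\Lin v^\perp$, the component of $v$ in $Z$ has a derivative bounded by $C\|w\|_{H^1}$. So $e^{t\Lin}\Pi$ has norm at most $C(1+|t|)$ on $H^1$. The same bound holds on $H^{-1}$ by~\eqref{fDual}, and on $L^2$ by interpolation. The remaining term $e^{-e_0t}\lambda(\overline w)\overline\Psi$ is bounded for $t\ge0$.
\end{proof}

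\begin{proof}[Proof of Theorem~$\ref{graph}$]
Let $\mathcal B_\omega$ be the closed ball of $H^1$ with center $Q$ and small radius $\omega>0$.

\Step1 Three types of data. Let $\varphi\in\mathcal B_\omega$. The parameters in~\eqref{fNorm} are conserved and satisfy $|\mu-1|+|\xi|\le C\omega$. Hence $\|\varphi^\sharp-Q\|_{H^1}\le C\omega$. By~\eqref{fS}, we have $\varphi^\sharp\in\He$ and $|Y(\varphi^\sharp)|\le\eps$, where $\eps=C_4\omega$. In this proof we write $y(t)=Y(u(t)^\sharp)$. Up to a linear change of time, this is the function $y$ of the solution with initial value $\varphi^\sharp$. Whenever $|y(t)|\le1$ or $|Y(u(t))|\le1$,
\begin{equation} \label{fCmp}
|y(t)-Y(u(t))|\le C\omega,\qquad d(u(t))\le C\bigl(d(u(t)^\sharp)+\omega\bigr).
\end{equation}
We say that $\varphi$ has type $0$ if $|y|<\delta$ on $[0,\Tma)$, in which case $\Tma=\infty$. Otherwise, we say that it has type $\pm$ if $y$ first leaves $(-\delta,\delta)$ through $\pm\delta$. Since $|y(0)|\le\eps$, Corollary~\ref{cNear} shows that
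\begin{equation} \label{fType}
\text{if $|y|<\delta$ on $[0,t]$ and $\pm y(t)>C_2\eps$, then $\varphi$ has type $\pm$.}
\end{equation}
By continuous dependence, the types $+$ and $-$ are therefore relatively open in $\mathcal B_\omega$. For type $0$, \eqref{fType}, Lemma~\ref{lDist} and~\eqref{fCmp} give
\begin{equation} \label{fZero}
\sup_{t\ge0}d(u(t))\le C\omega .
\end{equation}
For type $-$, the solution scatters by Proposition~\ref{pLow}. For type $+$, we have $Y(u(t))\ge\delta/2$ at some time, so that $d(u(t))\ge c$. If moreover $s\le1/2$, or $\varphi$ is radial and $\alpha\le4$, then $y$ never returns to $\eps$ after reaching $\delta$, by Proposition~\ref{pHigh}~(i). Hence $\Tma<\infty$ by Proposition~\ref{pHigh}~(ii).

\Step2 We claim that the following holds for small $\omega$. \emph{Let $\varphi,\widetilde\varphi\in\mathcal B_\omega$, where $\varphi$ has type $0$. If $w=\widetilde\varphi-\varphi$ satisfies}
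\begin{equation} \label{fCone}
\pm\lambda(w)\ge\tfrac12\|w\|_{L^2}>0,
\end{equation}
\emph{then $\widetilde\varphi$ has type $\pm$.}

Fix $\gamma\in(0,\frac14]$ such that $\|h\|_{L^2}\le2\gamma$ implies $\lambda(\Psi+h)\ge\frac34$ and $\langle\Psi+h,Q^{\alpha+1}\rangle\ge\frac34\nu$. Next, fix $T>0$ with $2C_3(1+T)+2\le\gamma e^{e_0T}$. We take $\beta$ small enough that Lemma~\ref{lLin} applies and that solutions issued from $\mathcal B_\beta$ satisfy $|Y|\le\delta/2$ on $[0,T]$. Finally, $\omega$ will be small compared with $\beta$. The constants $c,C$ below do not depend on $T,\beta,\omega$.

Let $\Phi$ be the time $T$ map of~\eqref{NLS}, multiplied by $e^{-iT}$. If $\psi,\widetilde\psi\in\mathcal B_\beta$ and $\widetilde\psi-\psi$ satisfies~\eqref{fCone}, then Lemmas~\ref{lLin} and~\ref{lGroup} give
\begin{equation} \label{fStep}
\Phi(\widetilde\psi)-\Phi(\psi)=e^{e_0T}\lambda(\widetilde\psi-\psi)(\Psi+h),\qquad\|h\|_{L^2}\le\gamma .
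\end{equation}
By~\eqref{fZero}, there are symmetries $\tau_k$ (a phase rotation composed with a translation), with $\tau_0$ the identity, such that $\psi_k=\tau_ku(kT)$ belongs to $\mathcal B_{C\omega}$. Set $\widetilde\psi_k=\tau_k\widetilde u(kT)$ and $w_k=\widetilde\psi_k-\psi_k$. With $\tau_k'=e^{iT}\tau_{k+1}\tau_k^{-1}$, we have $\psi_{k+1}=\tau_k'\Phi(\psi_k)$ and $\widetilde\psi_{k+1}=\tau_k'\Phi(\widetilde\psi_k)$. As $\omega\to0$, both $\Phi(\psi_k)$ and $\psi_{k+1}$ tend to $Q$, uniformly in $k$. So the parameters of $\tau_k'$ tend to those of the identity, and $\|\tau_k'\Psi-\Psi\|_{L^2}\le\gamma$ for small $\omega$.

Suppose $\widetilde\psi_k\in\mathcal B_\beta$ and $w_k$ satisfies~\eqref{fCone}. By~\eqref{fStep}, $w_{k+1}=e^{e_0T}\lambda(w_k)(\Psi+h_k)$ with $\|h_k\|_{L^2}\le2\gamma$. Therefore $w_{k+1}$ satisfies~\eqref{fCone} with the same sign, and
\begin{equation} \label{fGrow}
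|\lambda(w_{k+1})|\ge2|\lambda(w_k)|,\qquad\pm\langle w_{k+1},Q^{\alpha+1}\rangle\ge\frac\nu2\|w_{k+1}\|_{L^2}.
\end{equation}
Since $w_k$ is bounded in $L^2$, there is a first $k\ge1$ for which $v=\widetilde\psi_k-Q$ satisfies $\|v\|_{H^1}>\beta$. By continuity of $\Phi$, this norm is as small as we wish if $\beta$ and $\omega$ are small.

Now $S(Q+v)=S(\widetilde\varphi)\le S(Q)+C\omega^2$ and $\langle Lv,v\rangle\ge\|v\|_{H^1}^2-C\|v\|_{L^2}^2$. Since $\|v-w_k\|_{H^1}\le C\omega$, we deduce from~\eqref{fS} that $\|v\|_{H^1}\le C(\|w_k\|_{L^2}+\omega)$. Let $\widetilde y$ be the function $y$ associated with $\widetilde u$. Using~\eqref{fY}, \eqref{fCmp} and~\eqref{fGrow}, we obtain
\[
\pm\widetilde y(kT)\ge\nu\|w_k\|_{L^2}-\|v\|_{H^1}^2-C\omega\ge c\|v\|_{H^1}-C\omega\ge c\beta-C\omega .
\]
For small $\omega$, this exceeds $C_2\eps$, and $|\widetilde y|<\delta$ on $[0,kT]$. The claim follows from~\eqref{fType}.

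\Step3 Conclusion. Fix $\omega$ as in Step~2 and set $r_0=\omega/(1+\|\Psi\|_{H^1})$. Let $z\in B$. Step~2 with $\varphi=Q$ shows that $Q+z\pm r_0\Psi$ has type $\pm$. These two types are open, so $Q+z+\ell\Psi$ has type $0$ for some $\ell\in(-r_0,r_0)$. By Step~2 again, all larger values of $\ell$ give type $+$, and all smaller ones give type $-$. We call this value $\Gamma(z)$. Clearly $\Gamma(0)=0$. Two data of type $0$ cannot differ by a function satisfying~\eqref{fCone}, so $|\Gamma(z)-\Gamma(z')|\le\|z-z'\|_{L^2}$.

Properties (i) and (iii) now follow from Step~1. The type does not depend on $\omega$, so for $z\ne0$ we obtain (ii) from~\eqref{fZero} with $\omega$ replaced by $\|z+\Gamma(z)\Psi\|_{H^1}\le C\|z\|_{H^1}$. For $z=0$, (ii) is trivial.
\end{proof}

\section{Appendix: a virial-type inequality} \label{sApp}

We prove Lemma~\ref{lVir}. The construction of the weight and the plan of the proof are those of Yang~\cite{Y} and Liu and Yang~\cite{LY}. The one new point is that the right-hand side of~\eqref{fFish} involves only the set $\{\rho<\kappa\}$, which is essential in Section~\ref{sHigh}. We denote by $\HL$ the uncentered Hardy-Littlewood maximal operator on $\R$.

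Let $\rho=f^2$, where $0\le f\in H^1(\R)$ and $\int\rho=M(Q)$. Set
\[
m(z)=\int_{-\infty}^z\rho,\qquad\rho_{[r]}(z)=2\int_0^1(1-\tau)\rho(z+\tau r)\,d\tau,\qquad\rho^*=\sup_{r\in\R}\rho_{[r]} .
\]
Since $\rho_{[0]}=\rho$ and $\rho_{[r]}\le2M(Q)/|r|$, the supremum is attained, $\rho^*\ge\rho$, and $\rho^*$ vanishes at infinity. Moreover $|\rho_{[r]}'|\le\HL\rho'$ for every $r$. Hence $\rho^*$ is locally absolutely continuous and $|(\rho^*)'|\le\HL\rho'\in L^2$.

\Step1 The weight at level $\theta>0$. Let $U(z)=z^2/2-\theta^{-1}\int_0^zm$, and let $U_*$ be its convex envelope. By Taylor's formula,
\[
U(z+r)-U(z)-rU'(z)=\frac{r^2}2\bigl(1-\rho_{[r]}(z)/\theta\bigr).
\]
Thus $\{U_*<U\}$ is the bounded open set $\{\rho^*>\theta\}$. The derivative $U_*'$ is constant on the closure of each component of this set, and it equals $U'$ outside the set. So $g_\theta(z)=z-U_*'(z)$ is Lipschitz and equals $m/\theta$ on $\{\rho^*\le\theta\}$, and a.e.
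\begin{equation} \label{fSlope}
g_\theta'=1\ \text{ on }\{\rho^*>\theta\},\qquad g_\theta'=\rho/\theta\ \text{ on }\{\rho^*\le\theta\}.
\end{equation}
In particular, $0\le g_\theta'\le1$ and $0\le g_\theta\le M(Q)/\theta$.

Let $\widetilde\rho$ be a second density, with $\widetilde m-m\in L^2$. Since $g_\theta-m/\theta=(U-U_*)'$ has compact support,
\[
\int(g_\theta-m/\theta)(\widetilde g_\theta-g_\theta)=\int(U-U_*)(1-\widetilde g_\theta')\ge0 .
\]
Adding the same inequality with the two densities exchanged, we find
\begin{equation} \label{fMono}
\theta\|\widetilde g_\theta-g_\theta\|_{L^2}^2\le\int(\widetilde g_\theta-g_\theta)(\widetilde m-m).
\end{equation}

\Step2 Averaging. Set
\[
g=\frac1J\int_{\kappa e^{-J}}^\kappa g_\theta\,\frac{d\theta}\theta,\qquad h=g' .
\]
Then $0\le h\le1$ and $0\le g\le e^JM(Q)/\kappa$. By~\eqref{fMono},
\begin{equation} \label{fMonob}
\int(\widetilde g-g)(\widetilde m-m)\ge0,\qquad\|\widetilde g-g\|_{L^2}\le\frac{e^J}\kappa\|\widetilde m-m\|_{L^2}.
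\end{equation}
With $q=\min\{\kappa,\max\{\rho^*,\kappa e^{-J}\}\}$, formula~\eqref{fSlope} gives
\[
Jh=\log\frac{qe^J}\kappa+\rho\Bigl(\frac1q-\frac1\kappa\Bigr),\qquad Jh'=\Bigl(1-\frac\rho q\Bigr)\frac{q'}q+\Bigl(\frac1q-\frac1\kappa\Bigr)\rho' .
\]
Hence $h=1$ on $\{\rho\ge\kappa\}$ and $\|h'\|_{L^2}\le C(\kappa,J)\|\rho'\|_{L^2}$. We claim that
\begin{equation} \label{fFish}
\int|h'\rho'|\le\frac CJ\int_{\{\rho<\kappa\}}|f'|^2 .
\end{equation}

Let $f_\kappa=\min\{f,\sqrt\kappa\}$. On $\{\rho^*\ge\kappa\}$, we have $h'=0$ a.e. On $\{\rho^*<\kappa\}$, we have $\rho\le q$ and $|\rho'|\le2\sqrt q\,|f_\kappa'|$. The first term of $Jh'$ vanishes a.e. outside the set $\{\rho<\rho^*=q<\kappa\}$, on which $q'=(\rho^*)'$ a.e. Let $z$ be a point of this set at which $\rho^*$ is differentiable, and choose $r\ne0$ with $\rho^*(z)=\rho_{[r]}(z)$. The function
\[
\zeta\mapsto\rho_{[z+r-\zeta]}(\zeta)=\frac2{(z+r-\zeta)^2}\int_\zeta^{z+r}(z+r-\xi)\rho(\xi)\,d\xi
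\]
lies below $\rho^*$ and touches it at $z$. Comparing derivatives, we get $(\rho^*)'(z)=2(q(z)-\rho(z))/r$. Since $q(z)$ is a mean value of $\rho$, there is a point $z'$ between $z$ and $z+r$ where $\rho(z')=q(z)<\kappa$. Consequently,
\[
|(\rho^*)'(z)|\le\frac{4\sqrt{q(z)}}{|r|}\bigl(f_\kappa(z')-f_\kappa(z)\bigr)\le4\sqrt{q(z)}\,\HL f_\kappa'(z).
\]
Altogether, $J|h'\rho'|\le12(\HL f_\kappa')^2$ a.e., and~\eqref{fFish} follows from the maximal theorem.

\Step3 Time dependence. Fix $j$. Let $\rho,p,k,n$ be the integrals over $\{x_j=z\}$ of
\[
|u|^2,\qquad\im(\overline u\,\partial_ju),\qquad|\partial_ju|^2,\qquad\frac\alpha{\alpha+2}|u|^{\alpha+2},
\]
respectively, and let primes denote derivatives in $z$. Then $k,n\in C(I,L^1)$ and $p,\rho'\in C(I,L^1\cap L^2)$. Also, $f=\sqrt\rho\in H^1(\R)$, with $|f'|^2\le k$. The local conservation laws of mass and momentum read
\begin{equation} \label{fCons}
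\partial_tm=-2p,\qquad\frac d{dt}\int\phi\,p=\int\phi'(2k-n)+\frac12\int\phi''\rho' .
\end{equation}
The second identity is standard for $\phi\in C_{\mathrm c}^\infty(\R)$. By truncation and mollification, it holds for every bounded Lipschitz function $\phi(z)$ with $\phi''\in L^2$.

Let $g_j(t,\cdot)=g(t)$ be the weight associated with $\rho(t)$ in Step~2, and let $V_j=\int g\,p$. For $\tau>0$,
\[
V_j(t+\tau)-V_j(t)=\int g(t)\bigl(p(t+\tau)-p(t)\bigr)+\int\bigl(g(t+\tau)-g(t)\bigr)p(t+\tau).
\]
By~\eqref{fMonob} and~\eqref{fCons}, $\|g(t+\tau)-g(t)\|_{L^2}$ and both integrals are $O(\tau)$, locally uniformly in $t$. So $V_j$ is locally Lipschitz. Furthermore,
\[
p(t+\tau)=-\frac{m(t+\tau)-m(t)}{2\tau}+o(1)\quad\text{in }L^2,
\]
so the second integral is at most $o(\tau)$, by the first inequality in~\eqref{fMonob}. Using~\eqref{fCons} and~\eqref{fFish}, we conclude that for a.e. $t$,
\[
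\frac{dV_j}{dt}\le\int h(2k-n)+\frac12\int h'\rho'\le\int(2k-n)+\int_{\{\rho<\kappa\}}\Bigl(n+\frac CJk\Bigr).
\]
Summing over $j$ proves Lemma~\ref{lVir}. \qed

\end{document}
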